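\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\HFK}{\widehat{HFK}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Knot Floer homology bounds the number of minimal genus Seifert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Juh\'asz proved that knot Floer homology bounds the size of a family of
pairwise disjoint minimal genus Seifert surfaces. We remove the
disjointness hypothesis for hyperbolic knots: the total number of
isotopy classes is bounded by an explicit function of the genus and of
the rank of the top knot Floer homology group. Neither quantity is
enough by itself. It follows that the hyperbolic knots with given knot
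Floer homology have only finitely many different Kakimizu complexes.
\end{abstract}

\section{Introduction}
The knot Floer homology groups $\HFK(K,i)$ of a knot $K\subset S^3$,
defined by Ozsv\'ath--Szab\'o \cite{OSknots} and Rasmussen \cite{Ras},
carry a good deal of information about Seifert surfaces. The largest
$i$ for which they do not vanish is the genus $g$ of $K$
\cite{OSgenus}, and the size of the group in that degree is related to
the surfaces of genus $g$ by the next two theorems. Throughout, Seifert
surfaces are counted up to isotopy in the exterior of $K$.

\begin{thm}[Ghiggini \cite{Gh}, Ni \cite{Ni}]
If $\rk\HFK(K,g)=1$, then $K$ is fibred. In particular it has only one
minimal genus Seifert surface.
\end{thm}

\begin{thm}[Juh\'asz \cite{Jseifert}]\label{disjoint}
Let $n>0$. If $\rk\HFK(K,g)<2^{n+1}$, then $K$ has at most $n$ pairwise
disjoint, non-isotopic minimal genus Seifert surfaces.
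\end{thm}

Theorem \ref{disjoint} does not count surfaces which intersect one
another. A satellite knot can have infinitely many of these \cite{Ei}.
A hyperbolic knot has finitely many \cite{Wi}, but this is proved by
normal surface theory, and the resulting bound depends on a
triangulation. The following question therefore remains.

\begin{quest}\label{question}
Does the knot Floer homology of a hyperbolic knot bound the number of
its minimal genus Seifert surfaces?
\end{quest}

In genus one there is a universal bound, by work of Valdez-S\'anchez
\cite{VS}. In every higher genus the number is unbounded, by examples
of Tsutsumi \cite{Ts}. For alternating knots there are bounds in terms
of the crossing number \cite{HTT}. We answer Question \ref{question}
for all hyperbolic knots. Write $\Omega(r)$ for the number of prime
factors of $r$, counted with multiplicity, so that
$\Omega(r)\le\log_2r$.

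\begin{thm}\label{main}
Let $K$ be a hyperbolic knot of genus $g$ in $S^3$, and set
\[ k=\Omega\big(\rk\HFK(K,g)\big),\qquad b=\min\{2k+2,\,3g\},\qquad
   d=2g(3g-2)+1. \]
\begin{enumerate}
\item At most $b^{2k}$ minimal genus Seifert surfaces can be isotoped
off any given one.
\item $K$ has at most $b^{2kd}$ minimal genus Seifert surfaces.
\end{enumerate}
\end{thm}

Part (1) gives a bound which depends on the rank alone. For fixed genus
the bound in part (2) is polynomial in the rank. We do not claim that
the bounds are sharp, but Section \ref{examples} shows that part (2)
needs both the genus and the rank.

The proof takes place in the complement $M$ of a minimal genus Seifert
surface $R$. Floer homology limits the number of non-product layers
into which $M$ can be cut, so it is enough to count the possibilities
for the bottom layer. A cut-and-paste argument, of the kind used in
\cite{ST,Ka}, shows that different bottom layers sit over essentially
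disjoint parts of $R$. Many of them can then be stacked on top of one
another, and Floer homology applies a second time. Agol and Zhang
\cite{AZ} have used the non-product parts of such layers, the guts, to
study maximal disjoint families of surfaces.

The minimal genus Seifert surfaces of $K$ are the vertices of its
Kakimizu complex, whose dimension is what Theorem \ref{disjoint}
controls. Theorem \ref{main} controls the whole complex.

\begin{cor}\label{cor1}
Only finitely many simplicial complexes occur as Kakimizu complexes of
hyperbolic knots with given knot Floer homology.
\end{cor}

\begin{cor}\label{cor2}
If a hyperbolic knot has its top knot Floer homology group supported in
Maslov gradings of one parity, then the number of its minimal genus
Seifert surfaces is bounded in terms of the degree and the leading
coefficient of its Alexander polynomial.
\end{cor}

\section{Overview of the tools}
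We collect here the three groups of results on which the proof rests.
All manifolds are compact and orientable.

\subsection{Sutured Floer homology}
Juh\'asz associates a finitely generated Abelian group $SFH(M,\gamma)$
to a balanced sutured manifold. We only need the case in which $\gamma$
is a single annulus and $\partial M\setminus\operatorname{int}\gamma$
consists of two connected surfaces $R_-$ and $R_+$ of the same genus.

\begin{thm}[\cite{Jdecomp}; see also \cite{Jseifert,Jpoly}]\label{sfh}
Let $(M,\gamma)$ be as above, taut, and with $H_2(M)=0$.
\begin{enumerate}
\item The rank of $SFH(M,\gamma)$ is $1$ if $(M,\gamma)$ is a product,
and at least $2$ otherwise.
\item If a connected surface of the same genus as $R_\pm$, bounded by a
core of $\gamma$, cuts $M$ into $M_1$ and $M_2$, then
$\rk SFH(M)=\rk SFH(M_1)\cdot\rk SFH(M_2)$.
\item If $M$ is the exterior of a knot $K\subset S^3$ of genus $g$ cut
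along a minimal genus Seifert surface, then
$SFH(M,\gamma)\cong\HFK(K,g)$.
\end{enumerate}
\end{thm}

The lower bound in (1) goes back to Ghiggini \cite{Gh} and Ni
\cite{Ni}: a manifold which is not a product has two taut
decompositions which contribute independent classes.

\subsection{The characteristic submanifold}
We use the theory of Jaco--Shalen and Johannson in the following form.

\begin{thm}[\cite{JS,Jo}]\label{jsj}
Let $N$ be an irreducible $3$--manifold and $T\subset\partial N$ a
non-empty incompressible surface. There is a submanifold
$\Sigma\subset N$, with $\Sigma\cap\partial N\subset T$ and with
frontier made of incompressible annuli and tori, such that:
\begin{enumerate}
\item each component of $\Sigma$ is an $I$--bundle meeting $T$ in its
$\partial I$--bundle, or a Seifert manifold meeting $T$ in a union of
fibres;
\item every $\pi_1$--injective map
$(S^1\times I,S^1\times\partial I)\to(N,T)$ is homotopic, as a map of
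pairs, into $T$ or into $\Sigma$.
\end{enumerate}
\end{thm}

We also use two standard facts from \cite{Wa}. An incompressible
annulus in $R\times[0,1]$ with boundary in $R\times\{0\}$ is parallel
into $R\times\{0\}$, and an incompressible annulus in a solid torus is
boundary parallel.

\subsection{The Kakimizu complex}
The complex $MS(K)$ has a vertex for each isotopy class of minimal
genus Seifert surfaces of $K$. A set of vertices spans a simplex when
it has pairwise disjoint representatives.

\begin{thm}[\cite{ST,Ka,SS}]\label{diameter}
The complex $MS(K)$ is connected. If $K$ is hyperbolic of genus $g$,
then any two vertices are joined by a path of at most $2g(3g-2)+1$
edges.
\end{thm}

\section{Level surfaces and sutured Floer homology}
\subsection{Level surfaces}
\begin{dfn}
A \emph{slab} of genus $g\ge1$ is a connected irreducible sutured
manifold $(M,\gamma)$ such that
\begin{enumerate}
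\item $\gamma$ is one annulus, and $R_\pm$ are connected of genus $g$;
\item the core of $\gamma$ bounds no surface of genus less than $g$ in
$M$;
\item $H_2(M)=0$, and $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$.
\end{enumerate}
A \emph{level surface} is a connected, properly embedded surface of
genus $g$ whose boundary is a core of $\gamma$. Isotopies of level
surfaces keep the boundary in $\gamma$.
\end{dfn}

By (2) a slab is taut and its level surfaces are incompressible. Since
$H_2(M)=0$, a level surface $S$ cuts $M$ into a lower part
$N_S\supset R_-$ and an upper part $N^S\supset R_+$. Both parts are
irreducible and $\pi_1$--injective, and have $H_2=0$ by the
Mayer--Vietoris sequence. Hence both are slabs.

The \emph{height} $h(M)$ is the largest number of non-product slabs
that can appear when $M$ is cut along a disjoint, possibly empty,
family of level surfaces. By Theorem \ref{sfh} and the definition,
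\begin{equation}\label{height}
h(M)\le\Omega\big(\rk SFH(M,\gamma)\big),\qquad h(N_S)+h(N^S)\le h(M).
\end{equation}
In particular $h(M)=0$ exactly when $M$ is a product.

Two level surfaces $S$ and $T$ are in \emph{good position} if they are
transverse, their boundaries are disjoint, and every curve of $S\cap T$
is essential in both. Innermost disc arguments allow us to arrange
this. The \emph{lower envelope} is then the frontier of $N_S\cap N_T$,
and the \emph{upper envelope} is the frontier of $N_S\cup N_T$.

\begin{lemma}\label{envelope}
Each envelope consists of one level surface and, possibly, some tori.
\end{lemma}
\begin{proof}
Cut $S$ and $T$ along $S\cap T$. No resulting piece is a disc, and each
belongs to exactly one envelope. So the closed components of the
envelopes have $\chi\le0$, and the Euler characteristics of the two
envelopes add up to $2(1-2g)$. Each envelope has one boundary circle,
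and the component containing it has $\chi\le1-2g$. All these
inequalities must be equalities.
\end{proof}

We say that a loop in $R_-$ \emph{reaches} $S$ if it is freely
homotopic in $M$ to a loop in $S$. This depends only on the isotopy
class of $S$.

\begin{lemma}\label{reach}
If $S\subset N_T$, then every loop which reaches $T$ reaches $S$. A
loop which reaches $S$ is homotopic into $S$ within $N_S$.
\end{lemma}
\begin{proof}
Take $S$ disjoint from $T$, and make a homotopy $S^1\times I\to M$ from
the loop into $T$ transverse to $S$. Since $S$ separates $R_-$ from
$T$, the preimage of $S$ contains a core of $S^1\times I$. This proves
the first claim.

For the second, stop a homotopy into $S$ at the first core which maps
to $S$. The remaining circles in the preimage of $S$ bound discs. As
$S$ is $\pi_1$--injective, we can redefine the map on the outermost of
these discs so that they map into $S$.
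\end{proof}

Let $D\subset\operatorname{int}R_-$ be a subsurface, possibly empty,
whose boundary curves are essential and whose components have negative
Euler characteristic. We call $S$ \emph{flat over} $D$ if $N_S$
contains a product $D\times[0,1]$ which meets $\partial N_S$ exactly in
$D\times\{0\}=D$ and $D\times\{1\}\subset S$. Flatness is unchanged by
isotopies of $S$ or $D$ and passes to smaller subsurfaces. It implies
that all loops in $D$ reach $S$.

\begin{lemma}\label{join}
If $S$ and $T$ are flat over $D$, then there is a level surface $V$,
flat over $D$, such that both $S$ and $T$ can be isotoped into $N_V$.
\end{lemma}
\begin{proof}
Fix a collar $C=D\times[0,3]$ of $D$ in $M$. By uniqueness of collars
we may assume that $S\cap C=D\times\{1\}$ and $T\cap C=D\times\{2\}$.

We can put $S$ and $T$ in good position without moving them in $C$.
Indeed, a disc in $S$ or $T$ bounded by a curve of $S\cap T$ cannot
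contain a copy of a component of $D$, so it misses $C$. A ball bounded
by two such discs misses $C$ too, since every component of $C$ meets
$\partial M$.

Let $V$ be the level surface in the upper envelope. The set
$N_S\cup N_T$ has connected interior disjoint from $V$ and contains
$R_-$, so it lies in $N_V$. The surface $D\times\{2\}$ is part of the
upper envelope. Its components carry non-Abelian subgroups of
$\pi_1(M)$, so none of them lies in a torus. Hence
$D\times\{2\}\subset V$, and $V$ is flat over $D$.
\end{proof}

\subsection{Lowest surfaces}
Fix a hyperbolic metric with geodesic boundary on $R_-$. If $\Gamma$ is
a union of disjoint simple closed geodesics containing $\partial R_-$,
we call the components of $R_-\setminus\Gamma$ its \emph{regions}.
Every region contains a closed geodesic which crosses itself. Every
simple closed geodesic in a region is crossed by another closed
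geodesic of that region. Here and below, crossings are transverse.

Let $S$ be a level surface and apply Theorem \ref{jsj} to
$(N_S,R_-\cup S)$. Let $F_S\times[0,1]$ be the union of those
components of $\Sigma$ which are products running from $R_-$ to $S$
over a base of negative Euler characteristic, with $F_S\subset R_-$.
Then $S$ is flat over $F_S$.

Let $\Gamma_S$ consist of $\partial R_-$ and the geodesics isotopic to
the components of $\partial F_S$. A region of $\Gamma_S$ is \emph{free}
for $S$ if it is isotopic to the interior of a component of $F_S$.
Otherwise it is \emph{blocked} for $S$.

\begin{lemma}\label{window}
A closed geodesic which reaches $S$ does not cross $\Gamma_S$. If it
crosses itself, then it lies in a region which is free for $S$.
\end{lemma}
\begin{proof}
Lemma \ref{reach} gives a singular annulus in $N_S$ from the geodesic
to $S$. Its ends lie in different components of $R_-\cup S$, so it is
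homotopic into a component of $\Sigma$ meeting both. The geodesic is
therefore homotopic in $R_-$ into $F_S$, or into an embedded annulus
disjoint from $F_S$. In both cases it can be homotoped off
$\partial F_S$. In the second case it is a multiple of a simple curve.
\end{proof}

\begin{dfn}
A level surface $S$ is \emph{lowest} if $h(N_S)=1$. A lowest surface is
\emph{thick} if some region is blocked for it, and \emph{thin}
otherwise.
\end{dfn}

If $S$ is lowest and $U\subset N_S$ is a level surface, then either
$N_U$ is a product or $U$ is isotopic to $S$.

\begin{lemma}\label{apart}
Let $S$ and $T$ be non-isotopic lowest surfaces. Then $\Gamma_S$ and
$\Gamma_T$ do not cross, and the regions blocked for $S$ are disjoint
from the regions blocked for $T$.
\end{lemma}
\begin{proof}
Put $S$ and $T$ in good position, and let $U$ be the level surface in
the lower envelope. It lies in both $N_S$ and $N_T$. If $N_U$ were not
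a product, then $U$ would be isotopic to both $S$ and $T$. So $N_U$ is
a product, and we use it to identify $U$ with $R_-$.

Let $\Delta$ consist of $\partial R_-$ and the geodesics isotopic to
the curves of $S\cap T$ lying in $U$. Every curve of $\Delta$ reaches
both $S$ and $T$, so it crosses neither $\Gamma_S$ nor $\Gamma_T$. Each
region of $\Delta$ corresponds to a component of $U\setminus(S\cap T)$,
which lies in $S$ or in $T$. Call it an $S$--region or a $T$--region
accordingly.

All loops in an $S$--region reach $S$. By Lemma \ref{window} such a
region contains no curve of $\Gamma_S$, because that curve would be
crossed by a geodesic reaching $S$. The region contains a geodesic
which crosses itself, so it lies in a region free for $S$. The same
holds with $T$ in place of $S$.

Thus each curve of $\Gamma_S$ lies in $\Delta$ or in a $T$--region, and
each curve of $\Gamma_T$ lies in $\Delta$ or in an $S$--region. This
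proves the first claim. The intersection of a region blocked for $S$
with a region blocked for $T$ is an open subset of $R_-$ contained in
$\Delta$, so it is empty.
\end{proof}

We now describe the thin surfaces. Let $B\subset M$ be a properly
embedded incompressible annulus with
$\partial B\subset\operatorname{int}R_-$. The frontier of a regular
neighbourhood of $R_-\cup B$ is made of two copies of $B$ and of $R_-$
cut along $\partial B$. It has Euler characteristic $1-2g$ and contains
no sphere, so it consists of a level surface $S(B)$ and, possibly, some
tori. The isotopy class of $S(B)$ depends only on that of $B$, and
$B\subset N_{S(B)}$.

\begin{lemma}\label{thin}
Every thin surface $S$ is isotopic to $S(B)$ for an incompressible
annulus $B$ which is not parallel into $R_-$ and whose boundary curves
are isotopic to curves of $\Gamma_S$. Moreover $\Gamma_S$ has at most
two components besides $\partial R_-$.
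\end{lemma}
\begin{proof}
Since all regions are free, $\chi(F_S)=\chi(R_-)=\chi(S)$. Hence the
complements of $F_S$ in $R_-$ and of $F_S\times\{1\}$ in $S$ are unions
of annuli.

Let $Z$ be the closure of a component of
$N_S\setminus(F_S\times[0,1])$. Its boundary is made of annuli in $R_-$
and annuli in $S$, which alternate and are joined by \emph{vertical}
annuli, namely components of $\partial F_S\times[0,1]$ or the suture of
$N_S$. All these annuli are $\pi_1$--injective in $M$. So $Z$ is
irreducible and $\pi_1$--injective, and is bounded by tori. As
$\pi_1(M)$ contains no $\Z^2$, it is a solid torus.

If every such $Z$ met $R_-$ in a single annulus whose core generates
$\pi_1(Z)$, then $N_S$ would be a product. Choose $Z$ for which this
fails. Take a component of $Z\cap S$ together with its two adjacent
vertical annuli, and push their union into $Z$, keeping its boundary in
$R_-$. Call the result $B$. The curves of $\partial B$ are cores of
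annuli of $R_-\setminus F_S$, so they are isotopic to curves of
$\Gamma_S$.

Suppose that $B$ is parallel in $N_S$ to an annulus $A\subset R_-$. The
annulus $A$ contains no component of $F_S$, so it lies in one component
of $Z\cap R_-$, and the region of parallelism lies in $Z$. If
$Z\cap R_-$ is disconnected this is impossible, since the two curves of
$\partial B$ lie in different components. If $Z\cap R_-$ is connected,
the solid torus bounded by $A\cup B$ is a deformation retract of $Z$.
Its fundamental group is not generated by the core of $A$, which is
again a contradiction.

It follows that $N_{S(B)}\subset N_S$ is not a product. Hence $S(B)$ is
isotopic to $S$, and $B$ is not parallel into $R_-$ in $M$ either.

Finally, consider a component of $R_-\setminus\partial B$ of negative
Euler characteristic. Its parallel copy in the frontier cannot lie in a
torus, so all its loops reach $S(B)$. By Lemma \ref{window}, every
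curve of $\Gamma_S$ is isotopic to $\partial R_-$ or to a component of
$\partial B$.
\end{proof}

\begin{lemma}\label{annuli}
Let $c_1,\dots,c_n$ be disjoint, pairwise non-isotopic essential curves
in $R_-$. Up to isotopy there are at most $n^2$ incompressible annuli
in $M$ which are not parallel into $R_-$ and whose boundary curves are
isotopic to curves among the $c_i$.
\end{lemma}
\begin{proof}
Take disjoint annular neighbourhoods $A_i$ of the $c_i$ in
$\operatorname{int}R_-$, and fix $i\le j$. We claim that any finite
non-empty family of incompressible annuli with boundary isotopic to
$c_i$ and $c_j$ can be isotoped into one solid torus $Z$ with
$Z\cap\partial M=A_i\cup A_j$.

Begin with a collar $Z$ of $A_i\cup A_j$, and add the annuli one at a
time. At each stage $Z$ consists of one or two solid tori, and its
frontier consists of incompressible annuli. Isotope the next annulus
$B$ so that $\partial B$ lies in the interior of $A_i\cup A_j$ and $B$
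meets the frontier of $Z$ in essential circles. The union $Z'$ of $Z$
with a neighbourhood of $B$ is then a connected Seifert manifold, whose
regular fibre is homotopic to $c_i$.

A torus in the frontier of $Z'$ is compressible in $M$. It does not lie
in a ball, since it carries a fibre, so it bounds a solid torus. This
solid torus lies outside $Z'$, because $Z'$ meets $\partial M$. Its
meridian is not the fibre, so the Seifert fibration extends over it.
After adding all these solid tori we have a Seifert manifold whose
frontier consists of incompressible annuli. It is $\pi_1$--injective,
so its fundamental group contains no $\Z^2$, and it is a solid torus.
We take it as the new $Z$. This proves the claim.

An incompressible annulus in $Z$ is parallel to one of the two annuli
into which its boundary cuts $\partial Z$. So there are at most two
isotopy classes for each pair $i<j$. For $i=j$ there are also at most
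two, and one of them is parallel into $R_-$. The total is at most
$2\binom n2+n=n^2$.
\end{proof}

\subsection{An estimate on the number of level surfaces}
\begin{thm}\label{estimate}
A slab of genus $g$ and height $h$ has at most $b^{2h}$ isotopy classes
of level surfaces, where $b=\min\{2h+2,\,3g\}$.
\end{thm}

We first show that lowest surfaces can be stacked. This limits their
number in terms of $h$, and the theorem then follows by induction.

Let $S_1,\dots,S_m$ be pairwise non-isotopic lowest surfaces. Put
$\Gamma^0=\partial R_-$ and
$\Gamma^j=\Gamma_{S_1}\cup\dots\cup\Gamma_{S_j}$. By Lemma \ref{apart}
each $\Gamma^j$ is a union of disjoint simple closed geodesics. Let
$D_j$ be the union of those regions of $\Gamma^j$ which lie in a free
region for each of $S_1,\dots,S_j$. Thus $D_0=\operatorname{int}R_-$
and $D_j\subset D_{j-1}$. When speaking of flatness we shrink $D_j$
slightly to a compact subsurface.

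\begin{lemma}\label{stack}
Suppose that for each $j=1,\dots,m$ some loop $\alpha_j$ in $D_{j-1}$
does not reach $S_j$. Then $m\le h$.
\end{lemma}
\begin{proof}
We construct level surfaces $V_0,\dots,V_m$ with $V_j$ flat over $D_j$
and $h(N_{V_j})\ge j$. Let $V_0$ be a parallel copy of $R_-$. Given
$V_{j-1}$, both it and $S_j$ are flat over $D_j$, and Lemma \ref{join}
provides $V_j$. We may assume that $V_{j-1}$ lies below $V_j$.

The loop $\alpha_j$ reaches $V_{j-1}$, which is flat over $D_{j-1}$. It
does not reach $V_j$, for otherwise it would reach $S_j$ by Lemma
\ref{reach}. So the slab between $V_{j-1}$ and $V_j$ is not a product,
and $h(N_{V_j})\ge h(N_{V_{j-1}})+1$ by \eqref{height}.
\end{proof}

\begin{lemma}\label{count}
There are at most $b^2-b$ isotopy classes of lowest surfaces.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_m$ be pairwise non-isotopic thick surfaces. For each
$j$ choose a region of $\Gamma^j$ inside a region blocked for $S_j$,
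and in it a closed geodesic $\alpha_j$ which crosses itself. By Lemma
\ref{window} this geodesic does not reach $S_j$, and by Lemma
\ref{apart} it lies in $D_{j-1}$. Lemma \ref{stack} gives $m\le h$.
Also, the blocked regions of the $S_j$ are pairwise disjoint and each
has area at least $2\pi$, so $m\le2g-1$. Hence there are at most $b-1$
thick surfaces.

Next choose thin surfaces $S_1,S_2,\dots$ in such a way that
$\Gamma_{S_j}$ has a component $c$ which is not in $\Gamma^{j-1}$, and
continue for as long as this is possible. Since the surfaces are thin,
$D_{j-1}$ is the whole complement of $\Gamma^{j-1}$. The curve $c$ lies
in one of its regions, and some closed geodesic $\alpha_j$ of that
region crosses $c$. By Lemma \ref{window}, $\alpha_j$ does not reach
$S_j$. So by Lemma \ref{stack} the process stops after at most $h$
steps.

By Lemma \ref{thin}, the union of the $\Gamma_S$ over all thin surfaces
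$S$ therefore has $n\le2h+1$ components. These are disjoint simple
closed geodesics in a surface of genus $g$ with one boundary component,
so also $n\le3g-1$. By Lemmas \ref{thin} and \ref{annuli} there are at
most $n^2\le(b-1)^2$ thin surfaces. The total is at most
$(b-1)+(b-1)^2=b^2-b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
We argue by induction on $h$. If $h=0$, then every level surface has a
product below it and is isotopic to $R_-$.

Let $h\ge1$, and let $T$ be a level surface such that $N_T$ is not a
product. Cut $N_T$ into slabs so as to realise its height, and let $S$
be the top of the first non-product slab, counting from $R_-$. Then $S$
is a lowest surface, and $T$ is isotopic to a level surface of $N^S$.
By \eqref{height} we have $h(N^S)\le h-1$, so $N^S$ has at most
$b^{2(h-1)}$ level surfaces up to isotopy.

Lemma \ref{count} bounds the number of choices for $S$. Adding the
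class of $R_-$, we find at most
\[ 1+(b^2-b)\,b^{2(h-1)}\le b^{2h} \]
classes of level surfaces in $M$.
\end{proof}

\section{Applications of Theorem \ref{estimate}}
\subsection{Hyperbolic knots}
\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be a minimal genus Seifert surface for $K$, and let
$(M,\gamma)$ be the exterior of $K$ cut along $R$. Since $M$ is the
complement of a handlebody in $S^3$, it is irreducible and $H_2(M)=0$.
The core of $\gamma$ is a longitude of $K$, so it bounds no surface of
genus less than $g$.

The group $\pi_1(M)$ injects into the knot group, and its elements have
linking number zero with $K$. As $K$ is hyperbolic, every $\Z^2$ in the
knot group is conjugate to a finite index subgroup of the peripheral
group, and so contains an element of non-zero linking number. Therefore
$\pi_1(M)$ contains no $\Z^2$, and $M$ is a slab.

By Theorem \ref{sfh}(3) and \eqref{height} we have $h(M)\le k$. A
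minimal genus Seifert surface disjoint from $R$ is a level surface of
$M$, and level surfaces which are isotopic in $M$ are isotopic in the
knot exterior. Part (1) now follows from Theorem \ref{estimate}.

Part (1) says that every ball of radius one in $MS(K)$ has at most
$b^{2k}$ vertices. Hence a ball of radius $d$ has at most $b^{2kd}$
vertices. By Theorem \ref{diameter} such a ball contains every vertex,
which proves part (2).
\end{proof}

The diameter enters only in the last step, so any better bound for it
can replace $d$. For instance, Chen and Shen \cite{CS} give a bound
which is linear in $g$.

\begin{proof}[Proof of Corollary \ref{cor1}]
Knot Floer homology determines $g$ and $k$. By Theorem \ref{main} it
therefore bounds the number of vertices of $MS(K)$, and there are
finitely many simplicial complexes on a bounded number of vertices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
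The rank of $\HFK(K,g)$ is positive, and under the hypothesis it equals
the absolute value of its Euler characteristic. The latter is the
coefficient of $t^g$ in the symmetrised Alexander polynomial. So the
degree and the leading coefficient of this polynomial determine $g$ and
$k$, and Theorem \ref{main} applies.
\end{proof}

\subsection{The role of the genus and of the rank}\label{examples}
For each $g\ge2$, Tsutsumi \cite{Ts} constructs hyperbolic knots of
genus $g$ with arbitrarily many non-isotopic minimal genus Seifert
surfaces. So the rank cannot be omitted from Theorem \ref{main}.

The genus cannot be omitted from part (2) either. Let $K_g$ be the
two-bridge knot bounding a linear plumbing of $2g$ unknotted bands, of
which the first and the last have two full twists and the others have
one. This knot has genus $g$, and the leading coefficient of its
Alexander polynomial is $\pm4$. It is therefore not a torus knot, so it
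is hyperbolic. It is alternating, so $\rk\HFK(K_g,g)=4$ by
\cite{OSalt}.

Each of the $2g-1$ plumbings can be performed in two ways, recorded by
$n_1,\dots,n_{2g-1}\in\{0,1\}$. By Hatcher and Thurston
\cite[Theorem 1]{HT}, isotopy among the resulting surfaces is generated
by moves which change $n_{i-1}$ and $n_i$ by the same amount, where the
$i$th band has a single full twist. These moves preserve
$\sum(-1)^in_i$, which takes $2g$ values. Thus $K_g$ has at least $2g$
minimal genus Seifert surfaces, although its top knot Floer homology
group always has rank four.

\end{document}
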